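\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\cosupp}{\operatorname{cosupp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\fHom}{\operatorname{\mathit{hom}}}
\newcommand{\FPdim}{\operatorname{FPdim}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Proj}{\operatorname{Proj}}
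\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Rep}{\operatorname{\mathsf{Rep}}}
\newcommand{\Tilt}{\operatorname{\mathsf{Tilt}}}
\newcommand{\Stab}{\operatorname{\mathsf{Stab}}}
\newcommand{\stab}{\operatorname{\mathsf{stab}}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfE}{\mathsf E}
\newcommand{\sfK}{\mathsf K}
\newcommand{\sfY}{\mathsf Y}
\newcommand{\Db}{\mathsf D^{\mathrm b}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bbM}{\mathbb M}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bs}{\boldsymbol}
\newcommand{\lra}{\longrightarrow}

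\title[Stratification and cosupport]{Stratification and cosupport:\\ Finite symmetric tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite symmetric tensor category over an algebraically closed field of positive characteristic has finitely generated cohomology, and that its stable category is stratified and costratified by the cohomology ring. This settles the symmetric case of conjectures of Etingof and Ostrik and of Nakano, Vashaw and Yakimov. The results apply to all finite supergroup schemes and to the higher Verlinde categories.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The cohomology ring of a finite group governs the coarse structure of its modular representations. Benson, Carlson and Rickard \cite{BCR} made this precise by classifying the tensor ideal thick subcategories of the stable category of finite dimensional modules. Benson, Iyengar and Krause \cite{BIK11b,BIK12} did the same for localising and colocalising subcategories of the stable category of all modules. With Pevtsova, they found a second approach \cite{BIKP17}. It rests on the theorem that $\pi$-support and $\pi$-cosupport detect projectivity, together with a formula for the cosupport of a function object. The classifications have since been extended to finite group schemes \cite{BIKP17b,BIKP18}, also over noetherian rings \cite{BBIKP}, and the one for localising subcategories to \emph{unipotent} finite supergroup schemes \cite{BIKP22}.

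Over a field, the natural setting for these results is that of finite symmetric tensor categories. In positive characteristic this class is much larger than that of supergroup schemes. It contains the higher Verlinde categories $\Ver_{p^n}$ of \cite{BEO} and the representation categories of finite group schemes in them, and Coulembier and Flake \cite{CF} have recently shown that, over an algebraically closed field, every example arises in this way; see also \cite{OAI}. In this generality even the finite generation of cohomology, conjectured by Etingof and Ostrik \cite[Conjecture~2.18]{EO}, has been open; see the introduction of \cite{CF}. It was proved for group schemes by Friedlander and Suslin \cite{FS} and for supergroup schemes by Drupieski \cite{Dr}, while \cite{BE} has a conjectural description of the cohomology of $\Ver_{p^n}$. Nakano, Vashaw and Yakimov \cite{NVY} conjecture that cohomology classifies the tensor ideal thick subcategories, and the related tensor product formula is studied in \cite{BPW}. Beyond the cases above, their conjecture is known in characteristic zero, see the discussion in \cite{Sh}, and it has just been verified for $\Ver_8^+$ and $\Ver_8$ \cite{AAMM}.

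In this paper we treat all finite symmetric tensor categories $\sfC$ in positive characteristic. We write $H^*(\sfC)=\Ext^*_\sfC(\one,\one)$, and $\Stab\sfC$ for the category of all ind-objects of $\sfC$ modulo projectives.

\begin{maintheorem}
Let $\sfC$ be a finite symmetric tensor category over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}[\quad\rm(i)]
\item The algebra $H^*(\sfC)$ is finitely generated, and $\Ext^*_\sfC(Y,Y')$ is a finitely generated module over it for all $Y,Y'$ in $\sfC$.
\item Subsets of $\Proj H^*(\sfC)$ correspond bijectively, via support, to the tensor ideal localising subcategories of $\Stab\sfC$ and, via cosupport, to its Hom closed colocalising subcategories.
\item For all $M,M'$ in $\Stab\sfC$ one has
\begin{align*}
\supp(M\otimes M')&=\supp M\cap\supp M',\\
\cosupp\fHom(M,M')&=\supp M\cap\cosupp M'.
\end{align*}
\end{enumerate}
The same holds for the representations of a finite supergroup scheme over any field of positive characteristic.
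\end{maintheorem}

Part (i) is Theorem~\ref{th:fg}, and the rest is proved in Section~\ref{se:stratification}. There we also classify the tensor ideal thick subcategories, and obtain a general form of the detection theorem of \cite{BIKP17}.

No theory of $\pi$-points is available for $\sfC$. We work instead with one object, the diagonal algebra $\Delta$ in $\sfC\boxtimes\sfC$, which for a group scheme is the coordinate algebra with its two-sided action. The main technical result, Theorem~\ref{th:diagonal}, says that $\Delta$ generates the same tensor ideal thick subcategory as a Koszul object. All parts of the theorem follow from this. A comparable use of the diagonal in commutative algebra is found in \cite{BILP}.

To produce the Koszul object we need a substitute for the embedding of a group scheme in $\GL_N$. In Section~\ref{se:tilting} the alternating powers of a projective generator, studied by Coulembier, Etingof and Ostrik \cite{CEO}, are combined with the presentation of tilting modules from \cite{BEEO}. The outcome is a monoidal functor $\Db(\Rep\GL_N)\to\Db(\sfC)$. It does not take modules to objects of $\sfC$, but we show in Section~\ref{se:kernels} that it takes a high Frobenius twist of the natural module to a sum of shifted invertible objects, after passing to a finite Galois cover. The argument is modelled on Deligne's splitting criterion \cite{De68}. Section~\ref{se:descent} deals with the cover by means of the Evens norm \cite{Ev}, and in Section~\ref{se:diagonal} we transport the diagonal of a Frobenius kernel of $\GL_N$ to $\sfC$.

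The theorem of Friedlander and Suslin and the classification of thick ideals for finite group schemes are inputs to the proof. The fibre functors of \cite{CF,OAI} are not used. The symmetry is needed throughout, and we make no claim about finite tensor categories that are merely braided.

\section{Finite symmetric tensor categories}
\label{se:basics}

This section fixes notation and recalls the facts used later. Unless stated otherwise, $k$ is an algebraically closed field of characteristic $p>0$. A \emph{tensor category} is a symmetric tensor category over $k$ in the sense of \cite{EGNO}, and a \emph{tensor functor} is exact, $k$-linear and symmetric monoidal. Tensoring with a nonzero object is exact and faithful. In a finite tensor category the projective and injective objects coincide and form a tensor ideal, and the Frobenius--Perron dimension is a homomorphism from the Grothendieck ring to $\mathbb R$. Algebra objects are assumed to be commutative.

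\subsection*{Derived categories}
For a tensor category $\sfC$ set $\sfK(\sfC)=\Ind\Db(\sfC)$, and abbreviate $\sfK(\Rep G)$ to $\sfK(G)$. We regard $\sfK(\sfC)$ as a symmetric monoidal stable $\infty$-category, so that modules over algebras and relative tensor products are available \cite[Chapter~4]{Lu}. It contains $\Ind\sfC$, and its compact objects form $\Db(\sfC)$. When $\sfC$ is finite it is the homotopy category of complexes of injectives in $\Ind\sfC$; see \cite{Kr}.

The total cohomology $\cH x$ of an object $x$ is a graded object of $\Ind\sfC$. Graded objects obey the Koszul sign rule, and we view them as complexes with zero differential. The functor $\cH$ is symmetric monoidal and preserves filtered colimits. It detects isomorphisms between compact objects, though not between arbitrary ones.

Set $H^*(\sfC,x)=\Hom^*(\one,x)$, and let $H^\ev(\sfC)$ be the even part of $H^*(\sfC)$. Cohomology classes are always homogeneous. A \emph{thick ideal} is a tensor ideal thick subcategory, and $\langle x\rangle$ is the thick ideal of $\Db(\sfC)$ generated by $x$.

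\subsection*{Koszul objects}
Let $A$ be an algebra in $\sfK(\sfC)$ and $a\colon U\to A$ a morphism with $U$ invertible. We write $A/a$ for the cone of the multiplication $U\otimes A\to A$. For a sequence $\bs a$ of such elements and an $A$-module $x$, set
\[
x/\bs a=x\otimes_AA/a_1\otimes_A\cdots\otimes_AA/a_n.
\]
If the $a_i$ act as zero on $x$, then $x\to x/\bs a$ is a split monomorphism. As $b^2$ acts as zero on $A/b$, one gets the following standard fact.

\begin{lemma}
\label{le:koszul}
If each $a_i$ has a power in the ideal generated by $\bs b$, then $A/\bs b$ is in the thick subcategory generated by the objects $A/\bs a\otimes U$ with $U$ invertible.\qed
\end{lemma}

\begin{definition}
Let $B$ be an algebra in a finite tensor category $\sfC$. A class in $H^*(\sfC)$ \emph{vanishes on} $B$ if its image in $H^*(\sfC,B)$ is zero. We call $B$ \emph{cohomological} if $\one/\bs\theta$ is in $\langle B\rangle$ for some finite sequence $\bs\theta$ in $H^\ev(\sfC)$ that vanishes on $B$. We call $B$ \emph{radicial} if the kernel of the multiplication $B\otimes B\to B$ is nilpotent.
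\end{definition}

For a prime thick ideal $\cQ$ of $\Db(\sfC)$, the classes $\theta$ with $\one/\theta\notin\cQ$ are the homogeneous elements of a prime ideal $\rho(\cQ)$ of $H^\ev(\sfC)$; see \cite[Theorem~5.3]{Ba10}. A thick ideal that is disjoint from a multiplicative collection of objects lies in a prime with the same property \cite[Lemma~2.2]{Ba05}. Applied to $\langle B\rangle$ and the Koszul objects on classes vanishing on $B$, this gives a criterion.

\begin{lemma}
\label{le:criterion}
The algebra $B$ is cohomological if and only if for each prime $\cQ$ containing $B$ some class in $H^\ev(\sfC)\smallsetminus\rho(\cQ)$ vanishes on $B$.\qed
\end{lemma}

\begin{example}[Finite group schemes]
\label{ex:schemes}
Let $H$ be a finite group scheme. The ring $H^*(H,k)$ is noetherian \cite{FS}. If $x,x'$ are nonzero objects of $\Db(\Rep H)$ and the support variety of $x$ is contained in that of $x'$, then $x\in\langle x'\rangle$. This is the classification of thick ideals of the stable category from \cite{FP} and \cite[\S10]{BIKP18}, since a nonzero thick ideal contains the projectives. The variety of an algebra $B$ is defined by the classes that vanish on $B$. Thus \emph{every algebra in $\Rep H$ is cohomological}.
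\end{example}

\subsection*{The diagonal}
Let $\sfC$ be finite. The Deligne product $\sfC\boxtimes\sfC$ is a finite tensor category with cohomology $H^*(\sfC)\otimes_kH^*(\sfC)$. The tensor product is a tensor functor $\mu\colon\sfC\boxtimes\sfC\to\sfC$. It preserves projectives, so its right adjoint $\mu_*$ is exact. The \emph{diagonal} of $\sfC$ is the algebra $\Delta=\mu_*\one$. The projection formula gives isomorphisms
\begin{equation}
\label{eq:alpha}
\Delta\otimes(x\boxtimes\one)\cong\mu_*x\cong\Delta\otimes(\one\boxtimes x).
\end{equation}
Their composite is an isomorphism of symmetric monoidal functors from $\sfK(\sfC)$ to $\Delta$-modules.

For a projective generator $X$ of $\sfC$, the map
\begin{equation}
\label{eq:epi}
X\boxtimes X^*\lra\Delta
\end{equation}
adjoint to evaluation is an epimorphism. Indeed, for projective $P,P'$ the functor $\Hom(P\boxtimes P',-)$ takes it to the composition map
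\[
\Hom(P,X)\otimes_k\Hom(X,P'^*)\lra\Hom(P,P'^*),
\]
and this is onto because $P$ is a summand of a sum of copies of $X$.

\begin{lemma}
\label{le:generators}
Suppose that $\Delta$ is cohomological and that $\zeta_1,\dots,\zeta_n$ generate the algebra $H^\ev(\sfC)$. Then $\langle\Delta\rangle=\langle\one/(\bs\zeta\otimes1-1\otimes\bs\zeta)\rangle$.
\end{lemma}

\begin{proof}
The classes vanishing on $\Delta$ are those in the kernel of the multiplication of $H^*(\sfC)$. The $\zeta_i\otimes1-1\otimes\zeta_i$ are among them, so $\Delta$ is a summand of its tensor product with their Koszul object. They also generate this kernel up to radical, so Lemma~\ref{le:koszul} gives the other inclusion.
\end{proof}

\subsection*{Tannakian subcategories}
The \emph{image} of a tensor functor is the full subcategory of subquotients of its values. The next result is known; compare \cite[Proposition~1]{Be}.

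\begin{lemma}
\label{le:image}
Let $H$ be an affine algebraic group and $\omega\colon\Rep H\to\sfC$ a tensor functor, with $\sfC$ finite. The image of $\omega$ is equivalent to $\Rep K$ for a finite subgroup scheme $K$ of $H$, in such a way that $\omega$ becomes restriction.
\end{lemma}

\begin{proof}
Let $S$ be the quotient of the algebra $\omega(k[H])$ in $\Ind\sfC$ by a maximal ideal. The $S$-modules $S\otimes\omega(M)$ are finite sums of copies of the simple module $S$, and hence so are their subquotients. Thus $\Hom(\one,S\otimes-)$ is a fibre functor on the image, over the field $\Hom(\one,S)$. The image is therefore a finite Tannakian category, and it is neutral as $k$ is algebraically closed \cite{De90}. Now apply \cite[Proposition~2.21]{DM}.
\end{proof}

Let $\Gamma$ be a finite group and $\Rep\Gamma\subseteq\sfC$ a tensor subcategory. For a subgroup $E$ let $\sfC_E$ be the category of modules in $\sfC$ over the separable algebra $k[\Gamma/E]$ of functions on $\Gamma/E$. It is a finite tensor category, and $\sfC_\Gamma=\sfC$. The category $\sfC_1$ is the \emph{de-equivariantisation} of $\sfC$; objects of $\Rep\Gamma$ become \emph{trivial} in it, that is, sums of copies of $\one$. The group $\Gamma$ acts on $\sfC_1$, and by Galois descent $\sfC_E$ is the category of $E$-equivariant objects; see \cite[\S8.23]{EGNO}. The restriction functors between these categories have exact right adjoints, given by induction.

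\section{Tilting modules}
\label{se:tilting}

From now on $\sfC$ is a finite tensor category with projective generator $X$. In this section we construct a functor from the derived category of a general linear group to that of $\sfC$, and study it on Frobenius twists. Our reference for algebraic groups is \cite{Ja}, in particular II.4 and Appendix~E.

\subsection*{Alternating powers}
Let $A^n$ be the image of the antisymmetriser $\sum_{w\in S_n}\operatorname{sgn}(w)w$ on $X^{\otimes n}$. With $X$ placed in degree one, $A=\bigoplus_nA^n$ is the image of the canonical map of Hopf algebras from the tensor algebra of $X$ to its shuffle algebra. Hence $A$ is a commutative and cocommutative graded Hopf algebra, generated by its primitive subobject $X$. The shuffle formula for the coproduct shows that
\begin{equation}
\label{eq:binomial}
A^{a+b}\lra A^a\otimes A^b\lra A^{a+b}\quad\text{is multiplication by }\tbinom{a+b}a.
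\end{equation}
The following fact comes from \cite[\S4]{CEO}; we include a proof for completeness.

\begin{lemma}
There is a largest integer $N$ with $A^N\ne0$, and $A^N$ is invertible.
\end{lemma}

\begin{proof}
If $A^n\ne0$, the antisymmetriser is nonzero on the $S_n$-module $\Hom(X,X^{\otimes n})$, which therefore contains the projective cover of the sign module. The dimension of this cover equals the multiplicity of the trivial module in $kS_n$. So it is at least the dimension of any Specht module $S^\lambda$ with a trivial submodule. By \cite[Theorem~24.4]{James} one may take for $\lambda$ the partition with $m$ parts equal to $p^e-1$, and then $(\dim S^\lambda)^{1/n}\to m$ as $e\to\infty$ by the hook length formula. On the other hand $\dim\Hom(X,X^{\otimes n})=O(\FPdim(X)^n)$. Taking $m>\FPdim X$ shows that some $A^n$ is zero, and hence so are all later ones.

As $A$ is a finite Hopf algebra, $A^*\cong I\otimes A$ for an invertible graded object $I$; see \cite{Ta}. Compare the components of lowest degree.
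\end{proof}

Set $G=\GL_N$ and let $V$ be its natural module.

\begin{theorem}
\label{th:functor}
There is a $k$-linear symmetric monoidal functor $\Phi\colon\sfK(G)\to\sfK(\sfC)$ that preserves colimits and compact objects, and satisfies $\Phi(V)=X$. If a $G$-module $M$ has a good filtration, then $\cH\Phi(M)$ is zero in positive degrees.
\end{theorem}

\begin{proof}
We use the presentation in \cite[Definition~4.7, Theorem~4.14, Remark~4.15 and Appendix]{BEEO}. The category of polynomial tilting $G$-modules is the additive Karoubi envelope of the $k$-linear monoidal category generated by objects $\Lambda^aV$, with $\Lambda^aV=0$ for $a>N$, and by morphisms called merges, splits and crossings. These are the product, the coproduct and the signed flip of the exterior algebra. The relations are associativity, coassociativity, the bialgebra axiom, and \eqref{eq:binomial}. All of them hold in $A$, so there is a symmetric monoidal functor with $\Lambda^aV\mapsto A^a$. Since $A^N$ is invertible, it extends to $\Tilt G$, which is obtained by inverting $\Lambda^NV$.

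The bounded homotopy category of $\Tilt G$ is monoidally equivalent to $\Db(\Rep G)$. Applying our functor to complexes and passing to ind-objects gives $\Phi$. The last assertion holds because a finite dimensional module with a good filtration has a finite left resolution by tilting modules.
\end{proof}

\begin{example}
If $\sfC=\Rep H$, then $N=\dim X$ and $\Phi$ is restriction along $H\to\GL(X)$. If $p$ is odd, $\sfC$ consists of super vector spaces and $X=k^{1|1}$, then $N=p$. In this case $\Phi$ is not induced by a tensor functor $\Rep G\to\sfC$.
\end{example}

External products of tilting modules give in the same way a functor $\Phi\boxtimes\Phi\colon\sfK(G\times G)\to\sfK(\sfC\boxtimes\sfC)$. Its composite with $\mu$ is restriction to the diagonal subgroup, followed by $\Phi$.

\subsection*{Frobenius twists}
Let $F$ be the Frobenius endomorphism of $G$. We write $G_r$ for the kernel of $F^r$, and $M^{(r)}$ for the pullback of a module $M$ along $F^r$.

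\begin{lemma}
\label{le:exact}
For all large $r$ the functor $M\mapsto\cH\Phi(M^{(r)})$ is exact on $\Rep G$. The same is true for $\Phi\boxtimes\Phi$ and $\Rep(G\times G)$.
\end{lemma}

\begin{proof}
The alternating sum of the Frobenius--Perron dimensions of $\cH\Phi(M)$ defines a homomorphism from the character ring of $G$ to $\mathbb R$. Any such homomorphism is evaluation at a point $(x_1,\dots,x_N)$ of $(\mathbb C^\times)^N$. Take $r$ so large that each $x_a/x_b$ whose order is a power of $p$ has order dividing $p^r$. Let $\mathrm{St}_s$ be the Steinberg module of highest weight $(p^s-1)(N-1,\dots,1,0)$. The value of our homomorphism on $\mathrm{St}_s^{(r)}$ is
\[
\prod_{a<b}\ \sum_{i+j=p^s-1}x_a^{ip^r}x_b^{jp^r},
\]
which is nonzero by the choice of $r$. Thus $\cH\Phi(\mathrm{St}_s^{(r)})\ne0$ for all $s$.

Let $\delta\colon M''\to M'[1]$ be the connecting map of a short exact sequence. For large $s$ the module $\mathrm{St}_s\otimes M''^*\otimes M'$ has a good filtration, by the tensor identity and Kempf's vanishing theorem. As $\mathrm{St}_s$ is a Weyl module, $\mathrm{St}_s\otimes\delta=0$. So $\cH\Phi(\delta^{(r)})$ is annihilated by tensoring with a nonzero object, and must be zero. For $G\times G$ use $\mathrm{St}_s\boxtimes\mathrm{St}_s$.
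\end{proof}

Write $\widetilde\sfC$ for the finite tensor category of $\bbZ/2$-graded objects of $\sfC$, with the sign rule. Reducing degrees modulo two in Lemma~\ref{le:exact} gives a tensor functor $\Rep G\to\widetilde\sfC$. By Lemma~\ref{le:image} its image is $\Rep K$, for a finite subgroup scheme $K$ of $G$. Increasing $r$ by $s$ replaces $K$ by $F^s(K)$, which is reduced for large $s$. \emph{We fix $r\geqslant1$ such that Lemma~\ref{le:exact} applies and $K$ is a finite group.}

Let $\sfY$ be the class of bounded graded objects of $\sfC$ whose reduction modulo two is in $\Rep K$. It contains $\cH\Phi(M^{(r)})$ for each $M$ in $\Rep G$. The even objects of $\Rep K$ form a subcategory $\Rep\Gamma\subseteq\sfC$, with $\Gamma$ a finite group. Likewise, by Lemma~\ref{le:image}, the even objects in the image of $\Rep(K\times K)\to\widetilde{\sfC\boxtimes\sfC}$ form a subcategory $\Rep\Gamma'\subseteq\sfC\boxtimes\sfC$, with $\Gamma'$ a finite group. De-equivariantising by these groups, we get tensor functors
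\begin{equation}
\label{eq:covers}
\text{(a)}\quad\sfC\boxtimes\sfC\xrightarrow{\ \mu\ }\sfC\lra\sfC_1,
\qquad\qquad
\text{(b)}\quad\sfC\boxtimes\sfC\lra(\sfC\boxtimes\sfC)_1.
\end{equation}
Let $f\colon\sfC\boxtimes\sfC\to\sfE$ be one of them, and set $f_1=f(-\boxtimes\one)$ and $f_2=f(\one\boxtimes-)$.

\begin{lemma}
\label{le:period}
There is an invertible graded object $U$ of $\sfE$, with trivial symmetry on $U\otimes U$, such that $f_1Y$ and $f_2Y$ are sums of integer powers of $U$ for all $Y$ in $\sfY$. Either $U=\one[-2]$, or $U=\Pi[-1]$ for some $\Pi$ in $\sfE$ with $\Pi\otimes\Pi\cong\one$.
\end{lemma}

\begin{proof}
The image of $\Rep(K\times K)$ in $\widetilde\sfE$ is Tannakian, and its even objects are trivial by construction. If it has no nonzero odd object, take $U=\one[-2]$. Otherwise let $\Pi[-1]$ be an odd simple object. Then $\Pi\otimes\Pi^*$ is trivial and $\Hom(\one,\Pi\otimes\Pi^*)=k$, so $\Pi$ is invertible. The product of any odd object with $\Pi[-1]$ is trivial, and an invertible object of a Tannakian category has trivial symmetry. So $U=\Pi[-1]$ will do.
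\end{proof}

\section{Frobenius kernels}
\label{se:kernels}

We keep the functor $f\colon\sfC\boxtimes\sfC\to\sfE$ and the object $U$ from Lemma~\ref{le:period}. In this section we carry the diagonal of $G_r$ over to $\sfE$. As a first application we prove Theorem~\ref{th:formal}, which splits the image of $V^{(r)}$ into its cohomology.

For a graded vector space $R$ and an object $x$ of $\sfK(\sfE)$ set
\[
\sigma(R)=\bigoplus_{j\in\bbZ}R^j\otimes U^j,\qquad
h(x)=\bigoplus_{j\in\bbZ}\Hom(U^j,x),\qquad
\bar h(x)=\bigoplus_{j\in\bbZ}\Hom_{\mathrm{gr}}(U^j,\cH x),
\]
where $\Hom_{\mathrm{gr}}$ denotes morphisms of graded objects. The functor $\sigma$ is symmetric monoidal when graded vector spaces are given the symmetry without signs. So for an algebra $x$ the natural map $h(x)\to\bar h(x)$ is a homomorphism of commutative rings. We identify $\one[-2]$ with $U$ or $U^2$. Then $H^\ev(\sfE)$ is a subring of $h(\one)$, and contains the square of each homogeneous element.

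\subsection*{Induction from the Frobenius kernel}
Set $\Phi_i=f_i\Phi$ and $\Phi_{12}=f(\Phi\boxtimes\Phi)$, and
\[
W=\Phi(V^{(r)}),\qquad W_i=f_iW.
\]
Let $G$ act on itself by left translation, and let $G\times G$ act on $\bbM=\End_k(V)$ by $(a,b)m=bma^{-1}$. With $G_r$ embedded diagonally in $G\times G$, consider the algebras
\begin{gather*}
\cA=\Phi_{12}(k[\bbM]),\qquad\cB=\Phi_{12}(k[\bbM]^{(r)}),\qquad\cZ=\Phi_{12}(k[(G\times G)/G_r]),\\
\cO_i=\Phi_i(k[G]^{(r)}),\qquad\cO=\cO_1\otimes\cO_2.
\end{gather*}
The Frobenius maps, horizontally, and the map $(a,b)\mapsto ba^{-1}$, vertically, induce a commutative square of algebras
\begin{equation}
\label{eq:square}
\begin{array}{ccc}
\cB&\lra&\cA\\
\downarrow&&\downarrow\\
\cO&\lra&\cZ.
\end{array}
\end{equation}
Since $G/G_r$ is affine, induction from $G_r$ to $G$ is exact, and it takes $k$ to $k[G]^{(r)}$. So there are ring homomorphisms
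\[
z_i\colon H^\ev(G_r,k)=H^\ev(G,k[G]^{(r)})\lra h(\cO_i).
\]
Let $\bs z$ be the sequence of elements $z_1(\zeta)-z_2(\zeta)$ of $h(\cO)$, where $\zeta$ runs through a finite set of generators of $H^\ev(G_r,k)$.

\begin{lemma}
\label{le:transport}
The $\cO$-module $\cO/\bs z$ is in the thick subcategory generated by the modules $\cZ\otimes c$, with $c$ in $\Db(\sfE)$.
\end{lemma}

\begin{proof}
Let $\Psi$ be induction from $G_r\times G_r$ to $G\times G$, followed by $\Phi_{12}$. This is an exact lax monoidal functor to $\cO$-modules with $\Psi(k)=\cO$, so it takes the Koszul object on the classes $\zeta\otimes1-1\otimes\zeta$ to $\cO/\bs z$. By Example~\ref{ex:schemes} and Lemma~\ref{le:generators}, that Koszul object is in the thick subcategory generated by the modules $k[(G_r\times G_r)/G_r]\otimes L$ with $L$ simple. Each such $L$ extends to $G\times G$; see \cite[II.3.15]{Ja}. By the tensor identity, $\Psi$ takes these modules to $\cZ\otimes\Phi_{12}(L)$.
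\end{proof}

\subsection*{Formality}
We need the theorem of Friedlander and Suslin in the following form \cite[Theorems~1.2 and~1.5]{FS}. There are classes
\[
e_i\in\Ext_G^{2p^{i-1}}(V^{(r)},V^{(r)})\qquad\text{for }1\leqslant i\leqslant r
\]
such that $H^*(G_r,k)$ is a finite module over the subalgebra generated by the matrix coefficients of their restrictions to $G_r$.

\begin{theorem}
\label{th:formal}
Let $f$ be the functor \eqref{eq:covers}\,{\rm(a)}, so that $W_1$ is the image of $W$ in $\Db(\sfC_1)$. There is an isomorphism $W_1\cong\cH W_1$ inducing the identity on cohomology.
\end{theorem}

\begin{proof}
Here $\Phi_1=\Phi_2$, and $\Phi_{12}$ is restriction to the diagonal followed by $\Phi_1$. By Lemmas~\ref{le:exact} and~\ref{le:period}, the functor $M\mapsto\bar h\Phi_1(M^{(r)})$ is a fibre functor on $\Rep G$; we identify it with the forgetful one. In this way every rational $G$-module $M$ acquires a grading, compatible with tensor products, and $\cH\Phi_1(M^{(r)})=\sigma(M)$. In particular $\bar h(\cB)=k[\bbM]$ and $\bar h(\cO)=k[G\times G]$. The class $e_i$ induces an endomorphism $b_i$ of $\bar h(W_1)=V$.

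\begin{claim}
A homogeneous endomorphism $\varphi$ of $V$ of negative degree that commutes with $b_1,\dots,b_r$ is zero.
\end{claim}

Suppose that $\varphi\ne0$. Choose a homogeneous linear form $\ell$ on $\bbM$, necessarily of positive degree, with $\ell(\varphi)\ne0$; note that $\ell(1)=0$. Under conjugation $k[\bbM]$ has a good filtration, by the Cauchy formula. Hence $\cH\cA$ is zero in positive degrees, by Theorem~\ref{th:functor}, and $\ell$ maps to zero in $\bar h(\cA)$. By \eqref{eq:square} the function $\ell'(a,b)=\ell(ba^{-1})$ maps to zero in $\bar h(\cZ)$. Lemma~\ref{le:transport} now implies that $\ell'$ acts nilpotently on $\cH(\cO/\bs z)$.

As $\varphi$ is nilpotent, the line $1+t\varphi$ lies in $G$. Consider the homomorphism $H^\ev(G_r,k)\to\bar h(\cO_1)=k[G]$ induced by $z_1$. By the tensor identity it takes the matrix of $e_i$ to the matrix of functions $g\mapsto g^{-1}b_ig$, and these are constant on our line. The image of any element of $H^\ev(G_r,k)$ in $k[t]$ is therefore integral over $k$, and hence constant. It follows that the image of $\bs z$ in $k[G\times G]$ is contained in the maximal ideal $\mathfrak n$ of the point $(1,1+\varphi)$.

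Let $P$ be a projective generator of $\sfE$. For an $\cO$-module $x$ set
\[
T(x)=\bigoplus_{j\in\bbZ}\Hom_{\mathrm{gr}}\bigl((P\oplus P[1])\otimes U^j,\cH x\bigr).
\]
This is a homological functor to $k[G\times G]$-modules, and $T(\cO)$ is free of finite nonzero rank. If one ignores gradings, $T(x[1])\cong T(x)\cong T(x\otimes U)$. So for each term $z$ of $\bs z$ there is an exact sequence
\[
T(x)\xrightarrow{\ z\ }T(x)\lra T(x/z)\lra T(x).
\]
By induction and Nakayama's lemma, $T(\cO/\bs z)$ is finitely generated and its localisation at $\mathfrak n$ is nonzero. But $\ell'$ acts nilpotently on it, and $\ell'(1,1+\varphi)=\ell(\varphi)\ne0$. This contradiction proves the claim.
\medskip

We finish as in \cite{De68}. Set $Y=\one$ if $U=\one[-2]$, and $Y=\one\oplus\Pi$ otherwise. Put $\Lambda^s=\Ext^s_\sfE(Y,\one)$, and in the second case identify it with $\Ext^s_\sfE(Y,\Pi)$. The spectral sequence
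\[
E_2^{s,t}=\Ext^s_\sfE(Y,\cH^tW_1)\Longrightarrow\Hom(Y,W_1[s+t])
\]
has finitely many rows, and $E_2^{s,*}=\Lambda^s\otimes_kV$. The morphism $\Phi_1(e_i)$ acts on it, and is given by $1\otimes b_i$ on the second page. A first nonzero differential would be a map $\Lambda^s\otimes_kV\to\Lambda^{s+m}\otimes_kV$, with $m\geqslant2$, that lowers $t$ and commutes with each $1\otimes b_i$. Its components with respect to bases of $\Lambda^s$ and $\Lambda^{s+m}$ are zero, by the claim. So the spectral sequence degenerates, and the inclusion of each summand $U^j$ of $\cH W_1$ lifts to a morphism $U^j\to W_1$. The sum of these lifts is the required isomorphism.
\end{proof}

\section{Descent}
\label{se:descent}

The purpose of this section is to return from a de-equivariantisation to the original category. In this section only, $\Rep\Gamma\subseteq\sfC$ is an arbitrary tensor subcategory, with $\Gamma$ a finite group.

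\subsection*{Norms}
For subgroups $E'\leqslant E$ of $\Gamma$ and a bounded complex $x$ over $\sfC_{E'}$, tensor induction gives a complex
\[
\Nm_{E'}^E(x)=\bigotimes_{\gamma\in E/E'}\gamma x
\]
over $\sfC_E$. This construction is symmetric monoidal and preserves quasi-isomorphisms, so it induces a functor, not additive, on bounded derived categories. For $n$ even it takes $\one[n]$ to $\one[n|E:E'|]$, and so it acts on even cohomology classes. This is the norm of Evens \cite{Ev}, and the next lemma adapts a standard argument from group cohomology.

\begin{lemma}
\label{le:evens}
Let $B$ be an algebra in $\sfC$, let $\cQ_E$ be a prime of $\Db(\sfC_E)$, and let $\cQ$ be its preimage in $\Db(\sfC)$. If a class $\theta$ in $H^\ev(\sfC_E)\smallsetminus\rho(\cQ_E)$ vanishes on $B$, then so does some class in $H^\ev(\sfC)\smallsetminus\rho(\cQ)$.
\end{lemma}

\begin{proof}
We may assume $B\ne0$, so the degree $n$ of $\theta$ is positive. View $\one\oplus\one[n]$ as the linear polynomials in a variable $t$. Apply $\Nm_E^\Gamma$ to $(1,\theta)\colon\one\to\one\oplus\one[n]$, and then multiply polynomials. This yields $c=\sum_jc_jt^j$, with $c_j\in H^{jn}(\sfC)$ and $c_0=1$.

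The morphisms $(1,\theta)$ and $(1,0)$ agree after composition with the unit of $B$. Multiplication is a map of algebras $\Nm_E^\Gamma(B)\to B$, so $c_j$ vanishes on $B$ for $j>0$. Since $E$ fixes the trivial coset, the restriction of $c$ to $H^\ev(\sfC_E)[t]$ is divisible by $1+\theta t$. Modulo the prime $\rho(\cQ_E)$ this factor is not a unit. Hence $c_j\notin\rho(\cQ)$ for some $j>0$.
\end{proof}

\begin{theorem}
\label{th:descent}
Let $B$ be an algebra in $\sfC$. Suppose that its image in $\sfC_1$ is a product of algebras $B_s$ with $\Hom(\one,B_s)=k$, each of which is radicial and cohomological. Then $B$ is cohomological.
\end{theorem}

\begin{proof}
We use Lemma~\ref{le:criterion}. Let $\cQ$ be a prime containing $B$. Choose a subgroup $E$, minimal such that $\cQ$ is the preimage of a prime $\cQ_E$ of $\Db(\sfC_E)$. For $E'<E$, the primes of $\Db(\sfC_E)$ that come from $\Db(\sfC_{E'})$ are those not containing $k[E/E']$; see \cite[Theorem~1.7]{Ba18}. So $\cQ_E$ contains $k[E/E']$, and with it every complex induced from a proper subgroup.

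Write $\Nm=\Nm_1^E$. Given an exact sequence of complexes $0\to x'\to x\to x''\to0$, the complex $\Nm(x)$ has a filtration that starts with $\Nm(x')$ and ends with $\Nm(x'')$. The other subquotients are sums of complexes induced from the stabilisers of proper nonempty subsets of $E$, and so they lie in $\cQ_E$. Each morphism $u$ in $\Db(\sfC_1)$ is isomorphic to a monomorphism of complexes, and therefore
\begin{equation}
\label{eq:norm}
\Nm(\cone u)\cong\cone\Nm(u)\quad\text{in }\Db(\sfC_E)/\cQ_E.
\end{equation}
It follows that $\cP=\{x\mid\Nm(x)\in\cQ_E\}$ is a prime thick ideal of $\Db(\sfC_1)$.

The group $E$ permutes the factors $B_s$, so in $\sfC_E$ the algebra $B$ is a product of algebras $B_O$ indexed by the orbits. For each $O$ we find an even class outside $\rho(\cQ_E)$ that vanishes on $B_O$.

If $O$ has more than one element, then $B_O$ is an algebra over $k[E/E']$ for some $E'<E$. The latter is cohomological in $\Rep E$, by Example~\ref{ex:schemes}, and lies in $\cQ_E$. So a suitable class comes from $H^\ev(E,k)$.

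If $O=\{s\}$, then multiplication $\Nm(B_s)\to B_O$ is an epimorphism of algebras in $\sfC_E$, and its kernel is nilpotent because $B_s$ is radicial. Thus $\Nm(B_s)$ has a finite filtration by $B_O$-modules. Any $B_O$-module $M$ is a summand of $B_O\otimes M$, so $\Nm(B_s)\in\cQ_E$, that is, $B_s\in\cP$. By hypothesis some even class $\eta\notin\rho(\cP)$ vanishes on $B_s$. Then $\Nm(\eta)$ vanishes on $\Nm(B_s)$, hence on $B_O$, and $\Nm(\eta)\notin\rho(\cQ_E)$ by \eqref{eq:norm}.

The product of these classes vanishes on $B$ and is not in $\rho(\cQ_E)$. Lemma~\ref{le:evens} completes the proof.
\end{proof}

\section{The diagonal and finite generation}
\label{se:diagonal}

In this section we prove that the diagonal is cohomological. Throughout, $f\colon\sfC\boxtimes\sfC\to\sfE$ is the functor \eqref{eq:covers}\,(b), and we use the notation of Sections~\ref{se:tilting} and~\ref{se:kernels}.

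By adjunction, $\Hom_\sfE(\one,f\Delta)=\Hom_\sfC(\one,\mu(k[\Gamma']))$. By Lemma~\ref{le:image} this is the ring of invariants of a subgroup of $\Gamma'$ on $k[\Gamma']$, and so a product of copies of $k$. Thus $f\Delta$ is a product of algebras $B$ with $\Hom(\one,B)=k$. We fix one such factor $B$. From \eqref{eq:alpha} we get a $B$-linear monoidal isomorphism
\[
\alpha_x\colon B\otimes f_1x\xrightarrow{\ \sim\ }B\otimes f_2x,\qquad\text{natural in }x\in\sfK(\sfC).
\]

\subsection*{Coordinates}
The first step is to split $W_1$ and $W_2$ compatibly.

\begin{lemma}
\label{le:frames}
There are a graded vector space $L$ of dimension $N$ and isomorphisms $t_i\colon\sigma(L)\to W_i$ with $\alpha_W\circ(B\otimes t_1)=B\otimes t_2$.
\end{lemma}

\begin{proof}
For $Y$ in $\sfY$ the objects $f_iY$ are sums of powers of $U$, and $\alpha_Y$ is a map of graded objects. As $\Hom(\one,B)=k$, we have $\alpha_Y=B\otimes\beta_Y$ for a unique isomorphism of graded objects $\beta_Y\colon f_1Y\to f_2Y$. This applies to $\cH W$ and to $k[\Gamma]$. The objects $f_ik[\Gamma]$ are trivial, so they are ordinary finite dimensional $k$-algebras. Choose augmentations $\chi_i\colon f_ik[\Gamma]\to\one$ that correspond under the algebra isomorphism $\beta_{k[\Gamma]}$.

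The isomorphism of Theorem~\ref{th:formal} is adjoint to a morphism $\tau\colon W\to k[\Gamma]\otimes\cH W$ in $\Db(\sfC)$ that induces the unit map on cohomology. Hence
\[
\tau_i=(\chi_i\otimes1)\circ f_i(\tau)\colon W_i\lra f_i\cH W
\]
is an isomorphism. Since $\alpha$ is natural and monoidal, $(B\otimes\tau_2)\alpha_W=B\otimes\beta_{\cH W}\tau_1$. Choose an isomorphism $u\colon\sigma(L)\to f_1\cH W$, and set $t_1=\tau_1^{-1}u$ and $t_2=\tau_2^{-1}\beta_{\cH W}u$. The space $L$ is the value at $V$ of a fibre functor on $\Rep G$, so it has dimension $N$.
\end{proof}

The universal matrices over $k[\bbM]$ and $k[G]$ give maps $\cB\otimes W_1\to\cB\otimes W_2$ and isomorphisms $\cO_i^N\to\cO_i\otimes W_i$. Using $t_1$, $t_2$ and a homogeneous basis of $L$, we write them as $N\times N$ matrices $y$ over $h(\cB)$ and $g_i$ over $h(\cO_i)$. The entries are homogeneous, the diagonal entries of $y$ have degree zero, and $y$ maps to $g_2g_1^{-1}$ in $h(\cO)$. In a Koszul object, a matrix stands for the sequence of its entries.

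\begin{lemma}
\label{le:constant}
Let $k[y]$ and $k[g]$ be polynomial rings in $N^2$ variables, graded like the entries of $y$ and of $g_i$, and set $R=k[g][\det(g)^{-1}]$. The induced maps $\sigma(k[y])\to\cB$ and $\sigma(R)\to\cO_i$ are isomorphisms.
\end{lemma}

\begin{proof}
The entries of $y$ are the components of an isomorphism from a sum of powers of $U$ to $W_1\otimes W_2^*$, which is the image under $\Phi_{12}$ of the linear part of $k[\bbM]^{(r)}$. The monomials of degree $d$ give a morphism to the image of the part of degree $d$. It is an isomorphism on cohomology, by Lemma~\ref{le:exact}, because tensor functors commute with symmetric powers. As its source and target are compact, it is an isomorphism. Now sum over $d$.

The same argument identifies $\sigma(k[g])$ with $\Phi_i(k[\bbM]^{(r)})$, where $G$ now acts on $\bbM$ by left multiplication. The algebra $\cO_i$ is the telescope of multiplication by the determinant $\Lambda^NV^*\to(V^*)^{\otimes N}\to k[\bbM]$. The product of the dual basis vectors of $L$ identifies a power of $U$ with $\Phi_i(\Lambda^NV^{*(r)})$. The composite $(V^*)^{\otimes N}\to\Lambda^NV^*\to(V^*)^{\otimes N}$ is the antisymmetriser, so the determinant becomes $\det(g_i)$.
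\end{proof}

Thus $h(\cB\otimes x)=k[y]\otimes_kh(x)$ and $h(\cO_i\otimes x)=R\otimes_kh(x)$ for all $x$. The functors $h(-\otimes x)$ jointly detect isomorphisms, so Koszul objects on regular sequences can be computed as in commutative algebra:
\begin{equation}
\label{eq:regular}
\cB/(y-1)\cong\one,\qquad(\cB\otimes\cB)/(y\otimes1-1\otimes y)\cong\cB,\qquad\cO/(g_1-g_2)\cong\sigma(R).
\end{equation}
The middle isomorphism is one of $\cB\otimes\cB$-modules, obtained by factoring the multiplication of $\cB$ through the Koszul object.

\subsection*{The factors of the diagonal}
Evaluation at the identity matrix is invariant under conjugation, so it gives a map of algebras $\mu(\Phi\boxtimes\Phi)(k[\bbM])\to\one$. Take its adjoint, apply $f$, and project onto $B$. The result is a map of algebras
\[
\varepsilon\colon\cA\lra B.
\]
On the linear part of $k[\bbM]$ the adjoint is the map \eqref{eq:epi}, so $\cH\varepsilon$ is an epimorphism. Base change along $\cB\to\cA\to B$ turns the map $\cB\otimes W_1\to\cB\otimes W_2$ into $\alpha_W$, since over $\Delta$ both are adjoint to the identity of $W$. By Lemma~\ref{le:frames}, this means that $y$ maps to the identity matrix over $h(B)$.

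\begin{lemma}
\label{le:radicial}
The algebra $B$ is radicial, and $\bar\cA=\cA/(y-1)$ lies in $\langle B\rangle$.
\end{lemma}

\begin{proof}
As a module over $k[\bbM]^{(r)}$, the ring $k[\bbM]$ is graded free of finite rank. Filter it by the submodules generated in degrees at most $d$. This is a finite equivariant filtration whose subquotients have the form $k[\bbM]^{(r)}\otimes M$ with $M$ finite dimensional. There are two consequences. First, $\bar\cA$ is compact, because $\cB/(y-1)\cong\one$. Second, $\cA\otimes_\cB\cA$ is the image under $\Phi_{12}$ of the ordinary tensor product $k[\bbM]\otimes_{k[\bbM]^{(r)}}k[\bbM]$.

In the latter ring the kernel of the multiplication to $k[\bbM]$ is nilpotent. So if $\delta\colon\cA\to\cA\otimes\cA$ is the difference of the two inclusions, then for some $n$ the $n$-fold product
\begin{equation}
\label{eq:nilpotent}
\delta^n\colon\cA^{\otimes n}\lra\cA\otimes_\cB\cA\qquad\text{is zero.}
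\end{equation}
Since $y$ maps to $1$ over $B$, the middle isomorphism of \eqref{eq:regular} gives
\[
\cA\otimes_\cB B\cong\bar\cA\otimes B\qquad\text{and}\qquad B\otimes_\cB B\cong(B\otimes B)/(0,\dots,0),
\]
as modules over $\cA\otimes B$ and over $B\otimes B$, compatibly with the unit maps.

In particular $B\otimes B\to B\otimes_\cB B$ is a split monomorphism. As $\cH\varepsilon$ is an epimorphism, \eqref{eq:nilpotent} shows that the $n$-fold product of the difference map $B\to B\otimes B$ is zero. The image of the difference map generates the kernel of the multiplication, so $B$ is radicial.

Let $J$ be the kernel of $\cH\varepsilon\colon\cH\cA\to B$. On $J$ the map $(1\otimes\varepsilon)\delta$ is the inclusion of the first factor of $\cH\cA\otimes B$. By \eqref{eq:nilpotent}, the ideal $J^n$ maps to zero in the algebra $\cH(\cA\otimes_\cB B)$. So it annihilates $\cH\bar\cA\otimes B$, and hence $\cH\bar\cA$. Each cohomology object of the bounded complex $\bar\cA$ thus has a finite filtration by $B$-modules, and these lie in $\langle B\rangle$.
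\end{proof}

\begin{lemma}
\label{le:cohomological}
The algebra $B$ is cohomological.
\end{lemma}

\begin{proof}
Let $\mathsf L$ be the tensor ideal localising subcategory of $\sfK(\sfE)$ generated by $B$. It contains $\bar\cA$, and therefore also $\cZ/(y-1)=\cZ\otimes_\cA\bar\cA$, which is a colimit of objects $\cZ\otimes\cA^{\otimes j}\otimes\bar\cA$. By \eqref{eq:square} and Lemma~\ref{le:transport},
\[
\cO/(\bs z,\,g_2g_1^{-1}-1)\in\mathsf L.
\]

Identify both $h(\cO_1)$ and $h(\cO_2)$ with $R\otimes_kh(\one)$. For each of the chosen generators $\zeta$ of $H^\ev(G_r,k)$, expand $z_1(\zeta)-z_2(\zeta)\in R\otimes_kh(\one)$ in a homogeneous basis of $R$. Let $\bs\theta$ be the finite sequence of all nonzero coefficients. The isomorphism of $B$-algebras $\alpha\colon B\otimes\cO_1\to B\otimes\cO_2$ takes $g_1$ to $g_2$, by Lemma~\ref{le:frames}, so it induces the identity of $R\otimes_kh(B)$. By naturality it also takes $z_1(\zeta)$ to $z_2(\zeta)$. Hence $\bs\theta$ maps to zero in $h(B)$.

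In $h(\cO)=R\otimes_kR\otimes_kh(\one)$, the ideal generated by $\bs\theta$ and the entries of $g_1-g_2$ contains $\bs z$ and the entries of $g_2g_1^{-1}-1$. Lemma~\ref{le:koszul} and \eqref{eq:regular} yield
\[
\sigma(R)\otimes\one/\bs\theta\cong\cO/(g_1-g_2,\,\bs\theta)\in\mathsf L.
\]
The summand $\one/\bs\theta$ is compact, so it lies in $\langle B\rangle$ by \cite[Lemma~2.2]{Ne}. Replacing each term of $\bs\theta$ by its square gives a sequence in $H^\ev(\sfE)$ with the same properties.
\end{proof}

\begin{theorem}
\label{th:diagonal}
The diagonal of a finite tensor category is cohomological.
\end{theorem}

\begin{proof}
By Lemmas~\ref{le:radicial} and~\ref{le:cohomological}, Theorem~\ref{th:descent} applies to the algebra $\Delta$ and the subcategory $\Rep\Gamma'\subseteq\sfC\boxtimes\sfC$.
\end{proof}

\subsection*{Finite generation}
The first consequence is the conjecture of Etingof and Ostrik in the symmetric case.

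\begin{theorem}
\label{th:fg}
Let $\sfC$ be a finite symmetric tensor category. There is a finitely generated subalgebra of $H^\ev(\sfC)$ over which $\Ext^*_\sfC(Y,Y')$ is a finite module for all $Y,Y'$ in $\sfC$. In particular $H^*(\sfC)$ and $H^\ev(\sfC)$ are finitely generated algebras.
\end{theorem}

\begin{proof}
By duality we may take $Y=\one$. Choose $\theta_1,\dots,\theta_n$ in $H^\ev(\sfC\boxtimes\sfC)$ that vanish on $\Delta$ and satisfy $\one/\bs\theta\in\langle\Delta\rangle$. We may assume that they are nonzero, and hence of positive degree. The object $(X\boxtimes\one)\otimes\Delta=\mu_*X$ is injective, so $(X\boxtimes\one)/\bs\theta$ is isomorphic to a bounded complex of projectives. Set
\[
M_i=\Hom^*\bigl((X\boxtimes\one)/(\theta_1,\dots,\theta_i),\,\one\boxtimes Y'\bigr).
\]
These graded $k[\bs\theta]$-modules are bounded below, $M_n$ is finite dimensional, and $M_{i-1}/\theta_iM_{i-1}$ embeds in a shift of $M_i$. By descending induction and the graded Nakayama lemma, the module
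\[
M_0=\Hom(X,\one)\otimes_kH^*(\sfC,Y')
\]
is finitely generated over $k[\bs\theta]$. Finally $\Hom(X,\one)\ne0$, and the $\theta_i$ act on $M_0$ through their images under $H^*(\sfC)\otimes_kH^*(\sfC)\to k\otimes_kH^*(\sfC)$.
\end{proof}

\section{Stratification}
\label{se:stratification}

Now that $H^*(\sfC)$ is known to be noetherian, the theory of \cite{BIK08,BIK12} applies to its action on $\sfK(\sfC)$. Write $\Spec H^*(\sfC)$ for the set of homogeneous primes. Each such prime $\fp$ has an associated idempotent object $\varGamma_\fp\one$, and
\[
\supp x=\{\fp\mid\varGamma_\fp\one\otimes x\ne0\},\qquad\cosupp x=\{\fp\mid\fHom(\varGamma_\fp\one,x)\ne0\},
\]
where $\fHom$ is the function object. Either set is empty only for $x=0$. A triangulated subcategory is \emph{localising} if it is closed under coproducts, \emph{colocalising} if it is closed under products, and \emph{Hom closed} if it is stable under all functors $\fHom(x,-)$.

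\subsection*{Reduction to a polynomial ring}
Choose generators $\zeta_1,\dots,\zeta_n$ of $H^\ev(\sfC)$ of positive degree. Let $S$ be the graded polynomial ring on symbols with the same names, viewed as a dg algebra with zero differential. Each $k[\zeta_i]$ is free as an associative algebra, and $\RHom(\one,\one)$ is an $E_\infty$-algebra over $k$. Multiplying the maps given by the $\zeta_i$ therefore yields a map of associative algebras $S\to\RHom(\one,\one)$. Let $a$ be the direct sum of the simple objects of $\sfC$, and define
\begin{align*}
\mathbf L&\colon\mathsf D(S)\lra\sfK(\sfC),&\mathbf LM&=M\otimes_S\one,\\
\mathbf R&\colon\sfK(\sfC)\lra\mathsf D(S),&\mathbf Rx&=\RHom(\one,a\otimes x).
\end{align*}
We view $\Spec H^*(\sfC)$ as a closed subset of $\Spec S$.

\begin{lemma}
\label{le:LR}
The functors $\mathbf L$ and $\mathbf R$ preserve products and coproducts. Moreover $\supp_S\mathbf Rx=\supp x$ and $\cosupp_S\mathbf Rx=\cosupp x$.
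\end{lemma}

\begin{proof}
For compact $c$ one has $\RHom(c,\mathbf LM)=M\otimes_S\RHom(c,\one)$, and $\RHom(c,\one)$ is perfect over $S$ by Theorem~\ref{th:fg}. This settles the case of $\mathbf L$. The functor $\mathbf R$ is represented by the compact generator $a^*$, so it preserves products and coproducts, and it kills no nonzero object.

The maps $\mathbf R(\zeta_i\cdot\mathrm{id}_x)$ and $\zeta_i\cdot\mathrm{id}_{\mathbf Rx}$ commute, and their difference is zero on cohomology. As $S$ has global dimension $n$, a composite of $n+1$ maps that are zero on cohomology is zero. So the $q$th powers of the two maps agree when $q>n$ is a power of $p$. Thus $\mathbf R$ is linear over $k[\zeta_1^q,\dots,\zeta_n^q]$, a ring with the same spectrum as $S$. It remains to apply \cite[\S7]{BIK12}: a linear exact functor that preserves products and coproducts, and kills no nonzero object, preserves support and cosupport; and restricting the ring of operators replaces these sets by their images.
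\end{proof}

\begin{lemma}
\label{le:kernel}
Let $\mathsf T$ be a thick subcategory of $\sfK(\sfC)$ that is closed under tensoring with compact objects. Then $x$ is in $\mathsf T$ if and only if $\mathbf L\mathbf Rx$ is in $\mathsf T$.
\end{lemma}

\begin{proof}
Let $q_*$ be right adjoint to $\one\boxtimes-\colon\sfK(\sfC)\to\sfK(\sfC\boxtimes\sfC)$. Then $q_*\mu_*$ is the identity, and $q_*(x\boxtimes x')=\RHom(\one,x)\otimes_kx'$ by the K\"unneth formula. Consider the exact functor
\[
\Theta\colon\Db(\sfC\boxtimes\sfC)\lra\sfK(\sfC),\qquad\Theta(c)=q_*(c\otimes(x\boxtimes\one)).
\]
The Koszul resolution of $S$ as a bimodule identifies $\kappa=\one/(\bs\zeta\otimes1-1\otimes\bs\zeta)$ with $\one\otimes_{S\otimes S}S$. Therefore
\begin{align*}
\Theta(\Delta\otimes(a\boxtimes a))&\cong a\otimes a\otimes x,\\
\Theta(\kappa\otimes(a\boxtimes a))&\cong(\mathbf Rx\otimes_ka)\otimes_{S\otimes S}S\cong a\otimes\mathbf L\mathbf Rx.
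\end{align*}
Theorem~\ref{th:diagonal} and Lemma~\ref{le:generators} give $\langle\Delta\rangle=\langle\kappa\rangle$. Since $a\boxtimes a$ generates $\Db(\sfC\boxtimes\sfC)$, the objects $\Delta\otimes(a\boxtimes a)$ and $\kappa\otimes(a\boxtimes a)$ generate the same thick subcategory, and hence so do their images under $\Theta$. The lemma follows, as $\one$ is a summand of $a$.
\end{proof}

\subsection*{Classification}
We can now prove the main result.

\begin{theorem}
\label{th:stratification}
Let $\sfC$ be a finite symmetric tensor category. The assignments
\[
\cV\longmapsto\{x\mid\supp x\subseteq\cV\}\qquad\text{and}\qquad\cV\longmapsto\{x\mid\cosupp x\subseteq\cV\}
\]
are bijections from the subsets of $\Spec H^*(\sfC)$ to the tensor ideal localising subcategories and to the Hom closed colocalising subcategories of $\sfK(\sfC)$, respectively. For all $x,x'$ one has
\[
\supp(x\otimes x')=\supp x\cap\supp x',\qquad\cosupp\fHom(x,x')=\supp x\cap\cosupp x'.
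\]
The same statements hold for $\Stab\sfC$ and $\Proj H^*(\sfC)$.
\end{theorem}

\begin{proof}
Every localising subcategory of $\mathsf D(S)$ consists of the objects with support in some subset of $\Spec S$; see \cite[Theorem~8.1]{BIK11a}. The same holds for colocalising subcategories and cosupport \cite[Theorem~10.3]{BIK12}.

Let $\mathsf T$ be a tensor ideal localising subcategory of $\sfK(\sfC)$. Its preimage under $\mathbf L$ is localising, and so is given by a subset $\cV$. By Lemmas~\ref{le:kernel} and~\ref{le:LR},
\[
x\in\mathsf T\iff\mathbf L\mathbf Rx\in\mathsf T\iff\supp_S\mathbf Rx\subseteq\cV\iff\supp x\subseteq\cV.
\]
A Hom closed colocalising subcategory is closed under tensoring with compact objects, since these are dualisable. As $\mathbf L$ preserves products, the same argument applies to it. So both assignments are surjective. They are injective because each $\{\fp\}$ occurs as a support and as a cosupport: one has $\varGamma_\fp\one\ne0$ by \cite[Theorem~5.5]{BIK08}, and the objects with support in $\{\fp\}$ form a category equivalent to that of the objects with cosupport in $\{\fp\}$; see \cite[\S5]{BIK12}. The two formulas hold in any stratified tensor triangulated category, by \cite[Theorem~7.3]{BIK11a} and \cite[Theorem~9.5]{BIK12}.

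The category $\Stab\sfC$, with its tensor product and function object, identifies with the subcategory of acyclic complexes in $\sfK(\sfC)$; see \cite{Kr}. This is the right orthogonal of the projective objects, which generate the localising subcategory with support $\{\fm\}$, where $\fm=H^{>0}(\sfC)$. It thus consists of the objects whose support, or equivalently cosupport, omits $\fm$. The last assertion follows.
\end{proof}

Let $\stab\sfC$ be the stable category of $\sfC$ itself; it consists of the compact objects of $\Stab\sfC$.

\begin{corollary}
Support gives a bijection between the thick ideals of $\stab\sfC$ and the specialisation closed subsets of $\Proj H^*(\sfC)$. The Balmer spectrum of $\stab\sfC$ is homeomorphic to $\Proj H^*(\sfC)$.
\end{corollary}

\begin{proof}
Compact objects have closed support \cite[Theorem~5.5]{BIK08}, and every closed set is the support of a Koszul object. A thick ideal consists of the compact objects in the localising subcategory that it generates \cite[Lemma~2.2]{Ne}. So the first statement follows from Theorem~\ref{th:stratification}, and the second from \cite[Theorem~5.2]{Ba05}.
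\end{proof}

\subsection*{Detecting projectivity}
A coproduct preserving tensor triangulated functor $\alpha^*$ between rigidly compactly generated categories has a right adjoint $\alpha_*$, which has a right adjoint $\alpha^!$ of its own \cite{BDS}. The functors $\alpha^*$ and $\alpha^!$ play the roles of the restrictions of $K\otimes_kM$ and of $\Hom_k(K,M)$ along a $\pi$-point. The detection theorem of \cite{BIKP17} takes the following form.

\begin{corollary}
Let $\alpha_i^*\colon\Stab\sfC\to\mathsf U_i$ be a family of such functors. Suppose that each $\fp$ in $\Proj H^*(\sfC)$ is the radical of the kernel of $H^*(\sfC)\to\End^*_{\mathsf U_i}(\one)$ for some $i$. For $M$ in $\Ind\sfC$ the following are equivalent.
\begin{enumerate}[\quad\rm(i)]
\item $M$ is projective.
\item $\alpha_i^*M=0$ for all $i$.
\item $\alpha_i^!M=0$ for all $i$.
\end{enumerate}
\end{corollary}

\begin{proof}
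Clearly (i) implies the others. Fix $\fp$ and a corresponding functor $\alpha^*$. The localisation of $\alpha_*\one$ at $\fp$ is nonzero and $\fp$-torsion, so $\fp\in\supp\alpha_*\one$. One has $\alpha_*\alpha^*M\cong\alpha_*\one\otimes M$ and $\alpha_*\alpha^!M\cong\fHom(\alpha_*\one,M)$. By the formulas in Theorem~\ref{th:stratification}, condition (ii) forces $\supp M=\varnothing$ in $\Proj H^*(\sfC)$, and (iii) forces $\cosupp M=\varnothing$.
\end{proof}

\subsection*{Other fields}
The representations of a finite supergroup scheme are the modules over a finite dimensional triangular Hopf algebra, namely the bosonisation of its group algebra. The last assertion of the theorem in the Introduction is thus contained in the next result.

\begin{corollary}
Theorems~\ref{th:fg} and~\ref{th:stratification} hold for the category $\sfC$ of finite dimensional modules over a finite dimensional triangular Hopf algebra over any field $k$ of characteristic $p$.
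\end{corollary}

\begin{proof}
Ext groups of finite dimensional modules commute with field extension, so Theorem~\ref{th:fg} descends from the algebraic closure. Let $\xi$ be the map from the fibre of $\one\to\Delta$ to $\one$. A compact object $c$ lies in $\langle\Delta\rangle$ if and only if $c\otimes\xi^{\otimes m}=0$ for some $m$. Indeed, the objects with this property form a thick ideal containing $\Delta$, and each is a summand of $c\otimes\cone(\xi^{\otimes m})\in\langle\Delta\rangle$. This condition is insensitive to field extension, so the equality $\langle\Delta\rangle=\langle\kappa\rangle$ descends too.

The only other use of the hypothesis on $k$ in this section was that $a\boxtimes a$ generates $\Db(\sfC\boxtimes\sfC)$. This holds when the simple modules are absolutely simple. So Theorem~\ref{th:stratification} is true over some finite normal extension $k'$ of $k$.

The fibres of $\Spec(k'\otimes_kH^*(\sfC))\to\Spec H^*(\sfC)$ are the orbits of $\operatorname{Aut}(k'/k)$. The support and cosupport of $k'\otimes_kx$ are invariant under this group and map onto those of $x$, by \cite[\S7]{BIK12}; hence they are the full preimages. If $\supp x\subseteq\supp x'$, it follows that $k'\otimes_kx$ is in the tensor ideal localising subcategory generated by $k'\otimes_kx'$. Restricting scalars gives the same conclusion for $x$ and $x'$. This is the classification of localising subcategories, and the two formulas follow as before. Restriction of scalars also preserves products, so the same argument applies to cosupport.
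\end{proof}

\end{document}
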